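# A Chevalley theorem for centralizers and a uniform proof of Elashvili's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the centralizer $\mathfrak g^e$ of a nilpotent element through a generic lift of $e$ to $\mathfrak g[[t]]$. This gives a short, case-free proof of Elashvili's conjecture, and it proves the conjecture of Panyushev and Yakimova on the index of periodic contractions. We then determine the coadjoint invariants of every centralizer in terms of the Weyl group. The field of invariants is $k(\mathfrak h)^{Z_W(w)}$, where $w$ is the Kazhdan–Lusztig class of $e$, and the polynomial invariants are singled out by an integrality condition. As an application, we settle Premet's polynomiality problem for all classical Lie algebras.

## 1. Introduction

Let $\mathfrak g$ be a semisimple Lie algebra of rank $\ell$, with adjoint group $G$, Cartan subalgebra $\mathfrak h$, Weyl group $W$ and basic invariants $\chi=(f_1,\dots,f_\ell)$. We work over $k=\overline{\mathbb Q}\subset\mathbb C$. Theorems A, B and D extend to every algebraically closed field of characteristic zero by extension of scalars.

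### Previous results

Elashvili conjectured that $\operatorname{ind}\mathfrak g^x=\ell$ for all $x\in\mathfrak g$. Yakimova [Ya1] proved this for classical $\mathfrak g$, and de Graaf [dG] checked the exceptional types by computer. Charbonnel and Moreau [CM1] sought a general proof. Theirs uses the classification of rigid orbits, and a computer for seven of them.

An automorphism $\theta$ of order $m$ defines a grading $\mathfrak g=\bigoplus_{i=0}^{m-1}\mathfrak g_i$. The *periodic contraction* $\mathfrak g_{(0)}$ is obtained by setting $[\mathfrak g_i,\mathfrak g_j]=0$ whenever $i+j\ge m$. Panyushev and Yakimova conjectured that $\operatorname{ind}\mathfrak g_{(0)}=\ell$, as a generalization of Elashvili's conjecture [PY, Conjecture 3.1]. It is known in several cases, including $m\le3$, $\mathfrak{so}_N$, $G_2$, and inner automorphisms of $\mathfrak{sl}_n$ [PY].

The index counts the independent coadjoint invariants but does not describe them. Premet asked whether $S(\mathfrak g^e)^{\mathfrak g^e}$ is a polynomial algebra. This holds in types A and C [PPY] and for many orbits in other types [PPY, CM2]. It fails for the minimal orbit of $E_8$ [Ya2] and for an orbit of $D_7$ [CM2]. To my knowledge there was no description of the invariants for general $e$, and no classification in types B and D.

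### New results

**Theorem A.**

1. $\operatorname{ind}\mathfrak g^x=\ell$ for every $x\in\mathfrak g$.
2. $\operatorname{ind}\mathfrak g_{(0)}=\ell$ for every automorphism $\theta$ of finite order.

Statement (1) is known. What is new is its proof, which uses no classification, no induction and no computer. Statement (2) is new. Both are special cases of Proposition 3.1.

Now let $(e,h,e^-)$ be an $\mathfrak{sl}_2$-triple. Put $X=(\mathfrak g^e)^*$ and identify it with $\mathfrak g^{e^-}$ by the Killing form. For $0\ne f\in k[\mathfrak g]^G$, let ${}^ef$ be the lowest homogeneous component of $z\mapsto f(e+z)$ on $X$. It lies in $S(\mathfrak g^e)^{G_e}$ [PPY].

Let $w\in W$ represent the Kazhdan–Lusztig class of $e$, that is, the type of the Cartan subalgebra of $\mathfrak g((t))$ centralizing a generic lift of $e$ [KL, §9]. This class is known for every $e$; see [Yu2]. Let $W_w$ be the centralizer of $w$. For $r\in\mathbb Q$, let $\mathfrak h_r$ be the $e^{2\pi ir}$-eigenspace of $w$, so that $\mathfrak h=\bigoplus_{0<r\le1}\mathfrak h_r$. Grade $k[\mathfrak h]$ by giving degree $r\in(0,1]$ to the coordinates on $\mathfrak h_r$. Let $\operatorname{in}_wf$ be the lowest component of $f|_{\mathfrak h}$.

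Let $\mathcal P$ be the polynomial ring in the coefficients of a twisted arc
$$x(t)=\sum_{r>0}x_rt^r,\qquad x_r\in\mathfrak h_r .$$
Embed $k[\mathfrak h]$ in $\mathcal P$ by means of $\bar x=\sum_{0<r\le1}x_r$. Let $R\subset\mathcal P$ be the subalgebra generated by the coefficients of the power series $f_i(x(t))$. These objects depend only on $(W,w)$.

**Theorem B (Chevalley theorem for centralizers).**

1. The field $k(X)^{G_e}$ is generated by the elements ${}^ef$. There is an isomorphism
$$k(X)^{G_e}\xrightarrow{\ \sim\ }k(\mathfrak h)^{W_w},\qquad {}^ef\longmapsto\operatorname{in}_wf .$$
2. It restricts to an isomorphism of graded algebras
$$S(\mathfrak g^e)^{G_e}\xrightarrow{\ \sim\ }\{\varphi\in k[\mathfrak h]^{W_w}:\varphi\text{ is integral over }R\}.$$

For $e=0$ this is Chevalley's restriction theorem. The main step is a conjugacy theorem; "generic" is defined in §3.

**Theorem C.** Let $\gamma,\gamma'\in G\cdot e+t\mathfrak g(\mathbb C[[t]])$, with $\gamma$ generic. If $\chi(\gamma)=\chi(\gamma')$, then $\gamma$ and $\gamma'$ are conjugate under $G(\mathbb C[[t]])$.

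This is the generic case, in all types, of Yun's transitivity conjecture [Yu2, Conjecture 1.17]. Yun proved that conjecture for the classical types, for $G_2$, and for some further classes.

**Theorem D.** Let $e\in\mathfrak{so}_N$ have Jordan type $\lambda_1\ge\dots\ge\lambda_r>0$. Then $S(\mathfrak g^e)^{\mathfrak g^e}$ fails to be a polynomial algebra if and only if there is an index $i$ such that

- $\lambda_i,\lambda_{i+1},\lambda_{i+2},\lambda_{i+3}$ are even, positive and smaller than $\lambda_1$, and
- $\lambda_1+\dots+\lambda_{i-1}$ is even.

The smallest such partition is $(3,3,2,2,2,2)$, in type $D_7$. Together with [PPY], Theorem D answers Premet's question for all classical Lie algebras. Proposition 6.3 describes the algebra in every orthogonal case. In the exceptional types Theorem B applies, but I do not classify the polynomial cases.

## 2. Conventions and quoted results

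Put $A=\mathbb C[[t]]$, $F=\mathbb C((t))$ and $\Lambda=\mathfrak g(A)$. We write $\langle\,,\rangle$ for the Killing form and $\mathrm{Gr}=G(F)/G(A)$ for the affine Grassmannian. In dimension counts we restrict to finitely many Schubert cells and truncate elements of $\Lambda$ modulo $t^n$ for large $n$. Only differences of dimensions matter.

Besides basic structure theory, we use the following facts.

**(F1)** [Ko] The map $\chi$ restricts to an isomorphism on the Kostant slice. At a regular element, the gradients of the $f_i$ form a basis of the centralizer.

**(F2)** Tori over $\mathbb C((t))$ have trivial $H^1$. Hence, for a connected reductive group over this field, regular semisimple elements of the Lie algebra with the same invariants are rationally conjugate.

**(F3)** [CG, dCM] The Springer fibre $\mathcal B_e$ has dimension $d=\frac12(\dim\mathfrak g^e-\ell)$. The $W$-module $E=H_{2d}(\mathcal B_e,\mathbb C)^{G_e}$ is irreducible. The intersection form on $H_{2d}(\mathcal B_e)$, computed in the resolution of the nilpotent Slodowy slice, is nondegenerate. It is $G_e$-invariant, so it is also nondegenerate on $E$.

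**(F4)** Take $G$ simply connected. Let $\gamma\in\mathfrak g(F)$ be regular semisimple and topologically nilpotent, with centralizer $T\subset G(F)$ and affine Springer fibre $\mathrm{Fl}_\gamma$.

- $T$ has finitely many orbits on the irreducible components of $\mathrm{Fl}_\gamma$ [KL].
- $W_{\rm aff}=Q^\vee\rtimes W$ acts on $H_*(\mathrm{Fl}_\gamma)$ and commutes with $T$ [Lu].
- Each $H_i(\mathrm{Fl}_\gamma)$ has a finite $W_{\rm aff}\times T$-stable filtration on whose quotients $\mathbb C[Q^\vee]^W$ acts through $\mathbb C[\pi_0T]$. The map is induced by a group homomorphism $Q^\vee\to\pi_0T$ [Yu1, Theorem 1.3].

Fact (F4) is not used for Theorem A.

## 3. The index

Let $\theta^m=1$, let $\zeta$ be a primitive $m$-th root of unity, and let $\mathfrak g_i$ be the $\zeta^i$-eigenspace of $\theta$. Extend $\theta$ to $\mathfrak g(F)$, $G(F)$ and $\mathrm{Gr}$ by $(\theta x)(t)=\theta(x(\zeta^{-1}t))$. We view points of $\mathrm{Gr}$ as lattices $\operatorname{Ad}(g)\Lambda$. Put
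$$u=t^m,\qquad \mathfrak L=\mathfrak g(F)^\theta,\qquad\mathfrak p=\Lambda^\theta,\qquad\mathfrak p^+=(t\Lambda)^\theta .$$
Then $\mathfrak L$ is a form of $\mathfrak g$ over $\mathbb C((u))$, and $\mathfrak p$ is a $\mathbb C[[u]]$-lattice in it. We have $\mathfrak p/\mathfrak p^+=\mathfrak g_0$ and $\mathfrak p/u\mathfrak p=\mathfrak g_{(0)}$. Let $P$ and $G_0$ be the identity components of $G(A)^\theta$ and $G^\theta$.

Fix a nilpotent $e\in\mathfrak g_0$ and put
$$\mathcal O=G_0\cdot e,\qquad\mathcal X=\mathcal O+\mathfrak p^+,\qquad\ell_0=\operatorname{rk}\mathfrak g_0,\qquad d=\tfrac12(\dim\mathfrak g_0^e-\ell_0).$$

Call $\gamma\in\mathcal X$ *generic* if no truncation of $\gamma$ lies in a proper closed $P$-stable subset, defined over $k$, of the truncation of $\mathcal X$. Call $\gamma\in e+\mathfrak p^+$ a *universal lift* if the coefficients of $\gamma-e$ are algebraically independent over $k$. Universal lifts are generic. Generic elements are regular semisimple in $\mathfrak g(F)$, because the discriminant does not vanish identically on $\mathcal X$.

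For generic $\gamma$, let $\mathfrak t\subset\mathfrak L$ be its centralizer. Let $\mathfrak t_{\ge0}\subset\mathfrak t$ be the lattice of elements with integral eigenvalues. The skew form
$$B(x,y)=\langle\gamma,[x,y]\rangle$$
on $\mathfrak L$ has radical $\mathfrak t$. For lattices $M,M'$ write $[M:M']=\dim M/(M\cap M')-\dim M'/(M\cap M')$.

**Proposition 3.1.** Let $\gamma$ be generic. Then every nonzero elementary divisor of $B$ on $\mathfrak p$ is $1$ or $u$, and $\mathfrak t\cap\mathfrak p=\mathfrak t_{\ge0}$.

We compare $\Lambda$ with a lattice in which $\gamma$ has regular reduction. The next two lemmas follow the dimension theory of affine Springer fibres [KL, Be].

**Lemma 3.2.** If $\gamma$ is generic and $\Lambda'\in\mathrm{Gr}^\theta$ contains $\gamma$, then $[\mathfrak t_{\ge0}:\mathfrak t\cap\Lambda']\le d$.

*Proof.* The $\theta$-fixed locus of a Schubert cell is smooth, with tangent space $\mathfrak p/(\mathfrak p\cap\Lambda_1)$ at a point $\Lambda_1$. Its components are therefore $P$-orbits. So $\mathrm{Gr}^\theta$ is a countable union of $P$-orbits. Fix one of them, $Y$.

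For $\Lambda_1\in Y$, the Cartan decomposition shows that the image of $\Lambda\cap\Lambda_1$ in $\mathfrak g$ is a parabolic subalgebra. It is $\theta$-stable, so the image $\mathfrak q(\Lambda_1)$ of $\mathfrak p\cap\Lambda_1$ in $\mathfrak g_0$ is parabolic. The map $\Lambda_1\mapsto\mathfrak q(\Lambda_1)$ fibres $Y$ over a partial flag variety of $G_0$, with fibres of dimension
$$c=\dim\mathfrak p^+/(\mathfrak p^+\cap\Lambda_1).$$

The set $(e+\mathfrak p^+)\cap\Lambda_1$ is empty unless $e\in\mathfrak q(\Lambda_1)$. In that case it has codimension $c$ in $e+\mathfrak p^+$. The parabolics of a given type containing $e$ form an image of the Springer fibre of $e$ in $\mathfrak g_0$, so they form a variety of dimension at most $d$. Hence
$$\dim\{(\gamma_1,\Lambda_1)\in(e+\mathfrak p^+)\times Y:\gamma_1\in\Lambda_1\}\le\dim(e+\mathfrak p^+)+d .$$
Thus, for generic $\gamma$, the lattices in $Y$ containing $\gamma$ form a variety of dimension at most $d$.

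The maximal bounded subgroup of the centralizer of $\gamma$ in $G(F)^\theta$ is a pro-algebraic group with Lie algebra $\mathfrak t_{\ge0}$. Its orbit through $\Lambda'$ consists of $\theta$-stable lattices containing $\gamma$, and has dimension $[\mathfrak t_{\ge0}:\mathfrak t\cap\Lambda']$. ∎

After conjugation, $\theta=\operatorname{Ad}\nu(\zeta)\circ\sigma$, where $\sigma$ is a pinned automorphism with $\sigma^m=1$ and $\nu$ is a $\sigma$-fixed cocharacter of the maximal torus. Let $e_{\rm reg}$ be the regular nilpotent element of the pinning. The space $\mathfrak h^\sigma$ is a Cartan subalgebra of $\mathfrak g_0$. It is also the zero weight space of $\mathfrak g^\sigma$ for the principal $\mathfrak{sl}_2$. Therefore $\dim(\mathfrak g^{e_{\rm reg}})^\sigma=\ell_0$.

**Lemma 3.3.** There is $\Lambda'\in\mathrm{Gr}^\theta$ containing $\gamma$ such that $(\Lambda'/t\Lambda',\theta,\gamma\bmod t\Lambda')$ is isomorphic to $(\mathfrak g,\sigma,e_{\rm reg})$.

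*Proof.* Let $\kappa\in\Lambda$ be the point of the $\sigma$-stable Kostant slice with $\chi(\kappa)=\chi(\gamma)$. Then $\kappa(0)=e_{\rm reg}$. By uniqueness, $\kappa$ is fixed by the semilinear extension of $\sigma$. Since $\operatorname{Ad}\nu(t)$ intertwines the semilinear actions of $\sigma$ and $\theta$, we have $\operatorname{Ad}\nu(t)\kappa\in\mathfrak L$. By (F2), $\gamma=\operatorname{Ad}(g\nu(t))\kappa$ for some $g\in G(F)^\theta$. Take $\Lambda'=\operatorname{Ad}(g\nu(t))\Lambda$. ∎

*Proof of Proposition 3.1.* Let $N$ be an $A$-lattice with a semilinear action of $\theta$ and a unimodular equivariant bilinear form. Then
$$\operatorname{val}_u\operatorname{disc}(N^\theta)=\operatorname{rk}N-\dim(N/tN)^\theta. \tag{1}$$
Indeed, choose a basis of eigenvectors $n_j$ with eigenvalues $\zeta^{i_j}$, where $0\le i_j<m$. The $t^{i_j}n_j$ form a basis of $N^\theta$, so its discriminant has $t$-valuation $2\sum i_j$. Nondegeneracy modulo $t$ matches the nonzero exponents by $i\leftrightarrow m-i$, and (1) follows.

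Take $\Lambda'$ from Lemma 3.3 and put $\mathfrak p'=\Lambda'^\theta$. Applying (1) to the Killing form on $\Lambda$ and on $\Lambda'$ gives
$$2[\mathfrak p':\mathfrak p]=\dim\mathfrak g^\sigma-\dim\mathfrak g_0 .$$

For a lattice $M\subset\mathfrak L$, let $D(M)$ be the $u$-valuation of the discriminant of $B$ on $M/(M\cap\mathfrak t)$. Since $\gamma$ has regular reduction in $\Lambda'$, the form $B$ is unimodular on $\Lambda'/(\Lambda'\cap F\mathfrak t)$. This lattice reduces to $\mathfrak g/\mathfrak g^{e_{\rm reg}}$. By (1),
$$D(\mathfrak p')=\dim\mathfrak g-\ell-(\dim\mathfrak g^\sigma-\ell_0).$$
Changing the lattice gives $D(\mathfrak p)=D(\mathfrak p')+2[\mathfrak p':\mathfrak p]-2[\mathfrak t\cap\mathfrak p':\mathfrak t\cap\mathfrak p]$. Since $\dim\mathfrak g_0-\ell_0=\dim\mathcal O+2d$, we obtain
$$D(\mathfrak p)=(\dim\mathfrak g-\ell-\dim\mathcal O)-2\bigl(d-[\mathfrak t_{\ge0}:\mathfrak t\cap\mathfrak p']\bigr)-2[\mathfrak t_{\ge0}:\mathfrak t\cap\mathfrak p]. \tag{2}$$
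Both subtracted terms are nonnegative, the first by Lemma 3.2.

On the other hand, $B$ has rank $\dim\mathfrak g-\ell$. Its reduction modulo $u$ is $\langle\gamma(0),[x(0),y(0)]\rangle$, which has rank $\dim\mathcal O$. So exactly $\dim\mathfrak g-\ell-\dim\mathcal O$ nonzero elementary divisors are divisible by $u$. By (2), each of them equals $u$, and both subtracted terms vanish. ∎

The proof also shows that the lattice of Lemma 3.3 satisfies
$$[\mathfrak t_{\ge0}:\mathfrak t\cap\Lambda']=d. \tag{3}$$

*Proof of Theorem A.* (1) By the Jordan decomposition we may assume that $x=e$ is nilpotent. Take $m=1$ and a universal lift $\gamma=e+t\gamma_1+\cdots$. Write $B=B_0+tB_1+\cdots$. The kernel of $B_0$ is $\mathfrak g^e$. After eliminating a block on which $B_0$ is invertible, the remaining block is
$$tB_1|_{\mathfrak g^e}+O(t^2).$$
Its elementary divisors are $t$ or $0$, and exactly $\ell$ of them are $0$. So $B_1|_{\mathfrak g^e}$ has corank $\ell$. This is the Kirillov form of the generic functional $\langle\gamma_1,\cdot\rangle|_{\mathfrak g^e}$.

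(2) Take $e=0$ and a universal lift $\gamma\in\mathfrak p^+$. The functional $u^{-1}\langle\gamma,\cdot\rangle\bmod u$ is a generic element of $(\mathfrak p/u\mathfrak p)^*$. Its Kirillov form is $u^{-1}B\bmod u$, which has corank $\ell$ by Proposition 3.1. ∎

## 4. Proof of Theorem C

From now on $m=1$, so $\mathcal X=G\cdot e+t\Lambda$. In this section only, we replace $G$ by its simply connected cover. This does not change $G(A)$-conjugacy.

Let $o\in\mathrm{Gr}$ be the base point. For $y=g\cdot o$ put $\gamma^y=\operatorname{Ad}(g)^{-1}\gamma$, which is defined up to $G(A)$-conjugacy. Put
$$\Gamma_\gamma=\{y\in\mathrm{Gr}:\gamma^y\in\mathcal X\}.$$
By (F2), we must show that the centralizer $T$ of a generic $\gamma$ is transitive on $\Gamma_\gamma$. For $y\in\Gamma_\gamma$, the fibre $\mathcal B_y$ of $\mathrm{Fl}_\gamma\to\mathrm{Gr}$ is identified with $\mathcal B_e$ up to the action of $G_e$.

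We shall show that a second orbit would give an element of $\mathbb C[W_{\rm aff}]$ whose eigenvalues contradict (F4).

**Step 1: the Steinberg variety.** Let $\mathcal B\subset\mathrm{Fl}$ be the finite flag variety, and put
$$\mathcal Y=\{(\gamma,b)\in\Lambda\times\mathcal B:\gamma(0)\in\mathfrak n_b\},\qquad \mathrm{St}=\{(\gamma,b,x):(\gamma,b)\in\mathcal Y,\ x\in\mathrm{Fl}_\gamma\}.$$
The variety $\mathcal Y$ is smooth, of dimension $\dim\mathcal X+2d$. Let $\mathfrak i_x^+$ be the pro-nilpotent radical of the Iwahori subalgebra $x$. Let $\mathrm{St}_v$ be the part of $\mathrm{St}$ where $(b,x)$ has relative position $v\in W_{\rm aff}$. It is a vector bundle over the variety of such pairs. Its fibre $\mathfrak i_b^+\cap\mathfrak i_x^+$ has codimension $l(v)$ in $\mathfrak i_b^+$. So $\mathrm{St}_v$ is irreducible, of dimension $\dim\mathcal Y$. Let $Z_v$ be the cycle of its closure.

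The fibre of $\mathrm{St}$ over $\gamma\in\mathcal X$ is $\mathcal B_o\times\mathrm{Fl}_\gamma$. For generic $\gamma$ it has dimension at most $2d$, so $\dim\mathrm{Fl}_\gamma=d$. Each $\mathcal B_y$ already has dimension $d$, so $\Gamma_\gamma$ meets every Schubert cell in a finite set. For $\xi\in E$ and $y\in\Gamma_\gamma$, we get a class $\xi_y\in H:=H_{2d}(\mathrm{Fl}_\gamma,\mathbb C)$ supported on $\mathcal B_y$.

**Step 2: if $\gamma$ is generic and $y\in\Gamma_\gamma$, then $\gamma^y$ is generic.** Suppose that $y$ lies in the cell $\mathrm{Gr}^\mu=G(A)\mu(t)o$. Let $I$ be an irreducible component through $(\gamma,y)$ of
$$\{(\gamma_1,y_1)\in\mathcal X\times\mathrm{Gr}^\mu:y_1\in\Gamma_{\gamma_1}\}.$$
It is $G(A)$-stable and defined over $k$. It dominates $\mathcal X$ and has a finite fibre over $\gamma$, so $\dim I=\dim\mathcal X$. Consequently:

> (†) A non-dense, $G(A)$-stable, constructible subset of $I$ defined over $k$ has no point over a generic element of $\mathcal X$.

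Let $J\subset\Lambda\cap\operatorname{Ad}\mu(t)\Lambda$ be the fibre of $I$ over $\mu(t)o$. It is irreducible, because the stabilizer of that point in $G(A)$ is connected. The intersection of the two lattices has codimension $\dim\mathrm{Gr}^\mu$ in each of them. So the equality $\dim I=\dim\mathcal X$ says that $J$ has codimension $\dim\mathfrak g^e$ in this intersection, a condition symmetric in the two lattices. Therefore
$$I'=G(A)\cdot\bigl(\operatorname{Ad}\mu(t)^{-1}J\times\{\mu(t)^{-1}o\}\bigr)$$
is also irreducible of dimension $\dim\mathcal X$.

The fibre of $I'$ over $\gamma^y$ is nonempty. It is finite, since $\Gamma_{\gamma^y}$ is a translate of the countable set $\Gamma_\gamma$. Hence $I'$ dominates $\mathcal X$. So for any proper closed $G(A)$-stable $Z\subset\mathcal X$ defined over $k$, the condition $\gamma_1^{y_1}\in Z$ defines a non-dense subset of $I$. Now (†) gives $\gamma^y\notin Z$.

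**Step 3: every top-dimensional cycle on $\mathrm{St}$ comes from $\mathbb C[W_{\rm aff}]$.** Let $s$ be a simple affine reflection. Let $\mathfrak i_{x,s}^+\subset\mathfrak i_x^+$ be the pro-nilpotent radical of the parahoric of type $s$ containing $x$. The class of $\gamma$ in $\mathfrak i_x^+/\mathfrak i_{x,s}^+$ is a section of a line bundle on $\mathrm{St}$. Let $\iota$ be the inclusion of its zero scheme. This scheme is a $\mathbb P^1$-bundle, whose projection $p$ replaces $x$ by that parahoric. On Chow groups with complex coefficients put
$$\sigma_s=1+\iota_*p^*p_*\iota^! .$$
The same formula on $\mathrm{Fl}_\gamma$ gives Lusztig's action of $s$ on $H$. Indeed, that action is pulled back from Springer theory in semisimple rank one, where the reflection acts over the nilpotent cone by the correspondence $[\text{diagonal}]+[\mathbb P^1\times\mathbb P^1]$. This is Hotta's formula [Ho].

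Suppose that $vs>v$. The section cuts out a hyperplane subbundle of $\mathrm{St}_v$, whose $\mathbb P^1$-saturation has closure $Z_{vs}$. The rest of its divisor on $Z_v$ lies over relative positions smaller than $v$. Hence
$$\sigma_sZ_v=Z_{vs}+(\text{a combination of the }Z_{v'}\text{ with }l(v')\le l(v)).$$
By induction, every cycle $Z$ of dimension $\dim\mathcal Y$ on $\mathrm{St}$ equals $\tau Z_1$, for a linear combination $\tau$ of words in the $\sigma_s$.

For generic $\gamma$ and $\xi\in E$, regard $\{\gamma\}\times\xi_o$ as a cycle on the smooth variety $\mathcal Y$. Form its refined intersection with $Z$ along $\mathrm{St}\to\mathcal Y$ [Fu, §8.1], and push the result forward to $\mathrm{Fl}_\gamma$. Call this class $Z*\xi\in H$. Refined intersection commutes with Gysin maps, proper push-forward and flat pull-back. Also $Z_1*\xi=\xi_o$. Therefore
$$(\tau Z_1)*\xi=\tau\,\xi_o. \tag{4}$$

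**Step 4: the cycle attached to $I$.** Let $\alpha,\beta\in E$. These cycles are $G_e$-invariant, so $\alpha\times\beta$ is well defined on $\mathcal B_o\times\mathcal B_{y_1}$ at every point $(\gamma_1,y_1)\in I$. Taking the closure of this family gives a cycle $Z(\alpha,\beta)$ on $\mathrm{St}$, of dimension $\dim I+2d=\dim\mathcal Y$.

Let $\gamma_1$ be any generic element. Over a small analytic neighbourhood $U\subset\mathcal X$ of $\gamma_1$, the closure of $I$ coincides with $I$ and is a disjoint union of $\delta\ge1$ copies of $U$. Here $\delta$ is the degree of $I\to\mathcal X$. Near $\{\gamma_1\}\times\mathcal B_o$, the variety $\mathcal Y$ is the product of $U$ and a neighbourhood of $\mathcal B_e$ in the resolved slice. In this product, $U\times\alpha$ meets $\{\gamma_1\}\times\xi$ with intersection number $(\alpha,\xi)$, the form of (F3). Thus
$$Z(\alpha,\beta)*\xi=(\alpha,\xi)\sum_{(\gamma_1,y_1)\in I}\beta_{y_1}.$$
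Sum over a pair of dual bases of $E$ and use (4). We obtain $\tau\in\mathbb C[W_{\rm aff}]$ such that
$$\tau\,\xi_o=\sum_{(\gamma_1,y_1)\in I}\xi_{y_1}\qquad\text{for every generic }\gamma_1\text{ and every }\xi\in E. \tag{5}$$

**Step 5: conclusion.** Suppose that $y\in\Gamma_\gamma\setminus T\cdot o$, and take $I$ through $(\gamma,y)$. Then $\gamma$ and $\gamma^y$ are not $G(A)$-conjugate. Hence they are not conjugate modulo $t^n$ for some $n$, because the transporters are cosets of algebraic groups and satisfy the Mittag-Leffler condition.

By (†), the constructible subset of $I$ on which $\gamma_1$ and $\gamma_1^{y_1}$ are not conjugate modulo $t^n$ is dense. Applying (†) to its complement shows that no $y_1$ in (5) lies in the orbit of $o$ under the centralizer of $\gamma_1$.

By Step 2 we may apply (5) to $\gamma^z$ for each $z\in\Gamma_\gamma$. We find that $\tau\xi_z$ is a sum of $\delta$ classes $\xi_{z'}$, with $z'\in\Gamma_\gamma\setminus Tz$ independent of $\xi$.

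The span of the $\xi_z$ is a $T$-equivariant direct summand of $H$. So the finite-dimensional space $H_T$ of coinvariants contains $E\otimes M$, where $M=\mathbb C[\Gamma_\gamma/T]$. The group $W$ acts on the first factor. The element $\tau$ acts as $1\otimes a$, where the matrix $a$ has zero diagonal and all column sums equal to $\delta$. Thus $a$ has trace $0$ and has the eigenvalue $\delta>0$.

By (F4), $\mathbb C[Q^\vee]^W$ acts on each composition factor of $H_T$ through the augmentation. The trivial character of $Q^\vee$ is the only point of its $W$-orbit, so each composition factor has a nonzero $Q^\vee$-fixed vector. Hence $Q^\vee$ acts trivially on it, and $\tau$ acts through its image $\bar\tau\in\mathbb C[W]$.

Intersect a composition series of $H_T$ with $E\otimes M$. Since $E$ is irreducible, the intersections have the form $E\otimes M_i$, with $M_i$ stable under $a$. On every quotient, $\bar\tau\otimes1=1\otimes a$. So $\bar\tau$ acts on $E$ by a scalar, and this scalar is the only eigenvalue of $a$. This contradicts the facts that $\operatorname{tr}a=0$ and that $\delta>0$ is an eigenvalue. ∎

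## 5. Proof of Theorem B

Fix a universal lift $\gamma=e+t\gamma_1+\cdots$ and put $\xi=\langle\gamma_1,\cdot\rangle|_{\mathfrak g^e}$. Evaluation at $\xi$ embeds $k(X)$ in $\mathbb C$.

By the definition of $w$, an element of $G(\overline F)$ identifies $\mathfrak t$ with the space of Laurent series $\sum x_rt^r$, $x_r\in\mathfrak h_r$. Let $x$ be the series corresponding to $\gamma$. Since $\gamma$ is topologically nilpotent, $x$ has only positive exponents.

Let $\operatorname{pr}:\mathfrak g(F)\to\mathfrak t$ be the orthogonal projection. As $\Lambda$ is self-dual, $\operatorname{pr}\Lambda$ is the dual lattice of $\mathfrak t\cap\Lambda$. By Proposition 3.1 we have $\mathfrak t\cap\Lambda=\mathfrak t_{\ge0}$, whose dual consists of the series with exponents greater than $-1$. Hence
$$\operatorname{pr}(t\Lambda)=\mathfrak t_{>0}, \tag{6}$$
the lattice of series with positive exponents.

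**Lemma 5.1.**

1. The coefficients of $x$ are algebraically independent over $k$.
2. For large $n$, the coefficients of $\chi(\gamma)\bmod t^n$ have transcendence degree $n\ell-\frac12(\dim\mathfrak g^e+\ell)$ over $k$.

*Proof.* (1) Given $\eta\in t\Lambda$, choose a $k$-derivation $\partial$ of $\mathbb C$ with $\partial\gamma=\eta$ coefficientwise. Differentiating $\chi(\gamma)=\chi(x)$ gives $d\chi_\gamma(\eta)=d\chi_x(\partial x)$. The map $d\chi_\gamma$ kills $\mathfrak t^\perp$ and is injective on $\mathfrak t$, so $\partial x=\operatorname{pr}\eta$. By (6), $k$-derivations of $\mathbb C$ take arbitrary values on the coefficients of $x$. These are therefore algebraically independent.

(2) The transcendence degree is the dimension of the image of $d\chi_\gamma(t\Lambda)$ in $(A/t^n)^\ell$. Take $\Lambda'$ from Lemma 3.3. By (F1), $d\chi_\gamma$ identifies the dual lattice of $\mathfrak t\cap\Lambda'$ with $A^\ell$. By (3) and (6), $\operatorname{pr}(t\Lambda)$ has codimension $d+\ell$ in that dual lattice. ∎

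By (1), evaluation at $x$ embeds $\mathcal P$ in $\mathbb C$. It identifies $R$ with the algebra generated by the coefficients of $\chi(\gamma)$. We now compare subfields of $\mathbb C$.

Since $\mathfrak g=[\mathfrak g,e]\oplus\mathfrak g^{e^-}$, successive approximation conjugates $\gamma$ to $e+tz(t)$, with $z(t)\in\mathfrak g^{e^-}(A)$ and $z(0)=\xi$. So the leading term of $f(\gamma)$ is ${}^ef(\xi)\,t^{\deg{}^ef}$. The leading term of $f(x)$ is $\operatorname{in}_wf(\bar x)\,t^{\deg\operatorname{in}_wf}$. Therefore
$${}^ef(\xi)=\operatorname{in}_wf(\bar x),\qquad\deg{}^ef=\deg\operatorname{in}_wf. \tag{7}$$

**Lemma 5.2.** The elements $\operatorname{in}_wf$ generate the field $k(\mathfrak h)^{W_w}$.

*Proof.* They are $W_w$-invariant, since $W_w$ preserves the grading. Let $v$ be the valuation of $k(\mathfrak h)$ given by lowest degree. An element of $W$ that fixes $v$ preserves the degree filtration of $\mathfrak h^*$. The eigenspaces of $w$ are orthogonal for a $W$-invariant Hermitian form, so such an element preserves each eigenspace. The stabilizer of $v$ is therefore $W_w$. Distinct conjugates of $v$ are inequivalent, because they have the same nontrivial restriction to $k(\mathfrak h)^W$.

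Let $0\ne\varphi\in k[\mathfrak h]^{W_w}$ be homogeneous. By weak approximation there is $\psi\in k(\mathfrak h)$ with $v(\psi-\varphi)>v(\varphi)$ and $v(w'\psi)>v(\varphi)$ for all $w'\notin W_w$. The $W$-invariant function $\sum_{w'\in W}w'\psi$ has initial form $|W_w|\varphi$. Writing it as a quotient of invariant polynomials proves the lemma. ∎

*Proof of Theorem B(1).* By (7) and Lemma 5.2, $k(\mathfrak h)^{W_w}\subset k(X)^{G_e}$. By Theorem A and Rosenlicht's theorem, both fields have transcendence degree $\ell$.

Let $\alpha\in\operatorname{Aut}(\mathbb C/\operatorname{Frac}R)$. Then $\alpha\gamma\in e+t\Lambda$ has the same invariants as $\gamma$. By Theorem C, $\alpha\gamma=\operatorname{Ad}(g)\gamma$ for some $g\in G(A)$. It follows that $g(0)\in G_e$ and $\alpha\xi=g(0)\xi$. So $\alpha$ fixes $k(X)^{G_e}$ pointwise. Hence
$$k(X)^{G_e}\subset\operatorname{Frac}R\subset(\operatorname{Frac}\mathcal P)^{W_w}. \tag{8}$$
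The left side is algebraic over $k(\mathfrak h)$, which is algebraically closed in $\operatorname{Frac}\mathcal P$. So it is contained in $k(\mathfrak h)^{W_w}$. ∎

*Proof of Theorem B(2).* Suppose that $\Phi\in k(X)^{G_e}$ is integral over $R$. The ring $R$ lies in $\mathcal P$ and in the polynomial ring in the coefficients of $\gamma$. Both rings are normal. So $\Phi$ is a polynomial in $\bar x$ and a polynomial in $\xi$.

Conversely, let $\Phi\in k[X]^{G_e}$. It suffices to show that $\Phi(\xi)$ lies in every valuation ring $\mathcal V$ of $\mathbb C$ containing $R$.

The Kostant section $\kappa$ of $\chi(\gamma)$ lies in $\mathfrak g(\mathcal V[[t]])$. By (F2), $\gamma=\operatorname{Ad}(g)^{-1}\kappa$ for some $g\in G(F)$. The affine Grassmannian is ind-projective and $\mathcal V$ is strictly henselian, so
$$\mathrm{Gr}(\mathbb C)=\mathrm{Gr}(\mathcal V)=G(\mathcal V((t)))/G(\mathcal V[[t]]).$$
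Write $g=g'g''$ with $g'\in G(\mathcal V((t)))$ and $g''\in G(A)$. Then $\gamma'=\operatorname{Ad}(g'')\gamma=\operatorname{Ad}(g')^{-1}\kappa$ lies in $\mathcal X$ and has all its coefficients in $\mathcal V$.

The $G_e$-invariant function $\gamma_1\mapsto\Phi(\xi)$ extends to a $G$-invariant element $\tilde\Phi\in k[\mathcal O]\otimes k[\mathfrak g]$. Viewed as a function of the first two coefficients of an element of $\mathcal X$, it is $G(A)$-invariant. The ring $k[\mathcal O]$ is integral over $k[\overline{\mathcal O}]$, because the boundary of $\mathcal O$ has codimension at least two. Hence $\Phi(\xi)=\tilde\Phi(\gamma')\in\mathcal V$.

The gradings agree by (7), since the initial terms generate the field. ∎

By (7), the question whether the initial terms ${}^ef_i$ are algebraically independent concerns only $(W,w)$. Here is an application valid in all types.

**Corollary 5.3.** Suppose that $w$ is a regular element of order $m$ in Springer's sense, and let $d_i=\deg f_i$. Then the ${}^ef_i$ are algebraically independent, of degrees $\lceil d_i/m\rceil$, and $S(\mathfrak g^e)^{\mathfrak g^e}$ is a polynomial algebra.

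*Proof.* By (7), $\deg\operatorname{in}_wf_i$ is an integer, and it is at least $d_i/m$. By Springer's description of the eigenvalues of $w$ [Sp], the coordinates of $\mathfrak h$ have degrees $r_i=\lceil d_i/m\rceil-(d_i-1)/m$. The Jacobian of the $f_i|_{\mathfrak h}$ is the product of the positive roots. Its lowest degree is $\sum(d_i-1)/m$, since $\mathfrak h_{1/m}$ contains a regular vector. This lowest degree is at least $\sum\deg\operatorname{in}_wf_i-\sum r_i$, with equality exactly when the initial forms have nonzero Jacobian. The inequalities force equality throughout. Algebraic independence of the ${}^ef_i$ implies polynomiality by [CM2, Theorems 1.5 and 3.3]. ∎

## 6. Orthogonal Lie algebras

Let $\mathfrak g=\mathfrak{so}(V)$ with $\dim V=N\ge3$, and write $(\,,)$ for the form on $V$. Put $S=S(\mathfrak g^e)^{\mathfrak g^e}$ and $p_j=\lambda_1+\dots+\lambda_j$. We keep the universal lift $\gamma$, and we regard $S$ and $R$ as subrings of $\mathbb C$.

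Choose generators $v_a$ of the Jordan blocks so that $V$ is the orthogonal sum of the odd blocks and of pairs of equal even blocks. Put $s_a=e^{\lambda_a-1}v_a$. We normalize so that the matrix $J_{ab}=(s_a,v_b)$ is block diagonal, with a block $(1)$ for each odd part and a block $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ for each even pair.

The matrix $\omega_{ab}=(s_a,\gamma_1s_b)$ is a generic skew matrix, and it depends only on $\xi$. Write $\omega_{\le j}$ for its upper left $j\times j$ corner. Call $j$ a *vertex* if $j=0$ or $\lambda_j>\lambda_{j+1}$, where $\lambda_{r+1}=0$. At a vertex, $p_j\equiv j\pmod2$. For an even vertex $j$ put
$$\pi_j=\operatorname{Pf}\omega_{\le j}\ne0 .$$
The group $O(V)_e$ preserves the span of $s_1,\dots,s_j$ and acts on it with determinant $\pm1$. It multiplies $\pi_j$ by that determinant. In particular $\pi_j\in S$.

### 6.1 The component group

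**Lemma 6.1.** $S$ is integral over $R$ and is contained in the field generated by $R$ and the $\pi_j$.

*Proof.* The ring $S$ is integral over $S(\mathfrak g^e)^{G_e}$, so Theorem B gives the first claim.

Let $\rho_i$ act by $-1$ on the $i$-th odd block and by $1$ on the other blocks. The $\rho_i$ generate the component group of $O(V)_e$, and equal parts give the same class. We claim that each product $\rho_1\cdots\rho_{2i}$ acts trivially on $S$. The argument is of the kind used in [Ya1].

Let $V_1$ be the sum of all blocks up to and including the $2i$-th odd block, and let $V_2=V_1^\perp$. The number $j$ of blocks in $V_1$ is even. Our product has the same class as the involution $\rho=(-1_{V_1},1_{V_2})$. The $(-1)$-eigenspace of $\rho$ on $\mathfrak g^e$ is $\operatorname{Hom}_{k[e]}(V_1,V_2)$. This is isomorphic to $V_2^{\,j}$ by $\phi\mapsto(\phi v_a)_{a\le j}$, because $V_1$ contains the largest blocks.

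Consider the $\rho$-fixed functional $z\mapsto\sum_{a=1}^{j/2}(zv_{2a-1},v_{2a})$. Its Kirillov form on that eigenspace is
$$\sum_a\bigl((\phi v_{2a-1},\psi v_{2a})-(\psi v_{2a-1},\phi v_{2a})\bigr),$$
which is nondegenerate. So $G_e^\circ\cdot X^\rho$ is dense in $X$. For $\Phi\in S$, the invariant $\Phi-\rho\Phi$ vanishes on $X^\rho$, and hence everywhere. This proves the claim.

The element $-1_V$ also acts trivially. So a character of the component group occurring in $S$ takes equal values on $\rho_{2i-1}$ and $\rho_{2i}$, and is trivial on a last unpaired $\rho_i$. Every such character is the character of a product of $\pi_j$'s. Multiplying an eigenvector in $S$ by this product gives a $G_e$-invariant, which lies in $\operatorname{Frac}R$ by (8). ∎

### 6.2 A polynomial ring containing $S$

Put $c_m=\operatorname{tr}\bigwedge^m\gamma$. As basic invariants take $c_2,c_4,\dots$, with $\operatorname{Pf}\gamma$ in place of $c_N$ when $N$ is even.

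Expand $c_m$ as a sum of principal minors in the Jordan basis. In a term with $i$ factors not coming from $e$, the factors coming from $e$ join the $m$ basis vectors into $i$ strings inside Jordan blocks. So $m\le p_i$, and
$$\operatorname{ord}_tc_m\ge\nu(m):=\min\{i:p_i\ge m\},\qquad\operatorname{ord}_t\operatorname{Pf}\gamma\ge r/2. \tag{9}$$
We call the coefficients in these degrees the *leading coefficients*. They lie in $S$ by (7).

If $m=p_i$, the strings must be whole blocks. The coefficient of $v_a$ in $\gamma_1s_b$ is $(J^{-1}\omega)_{ab}$. Hence the coefficient of $t^i$ in $c_{p_i}$ is
$$(-1)^{p_i-i}\sum_I\det(J^{-1}\omega)_{I,I}, \tag{10}$$
where $I$ runs over the sets of $i$ blocks of total size $p_i$. At an even vertex $j$ this equals $\pi_j^2$. For $N$ even we normalize $\operatorname{Pf}\gamma$ to have leading coefficient $\pi_r$.

A *run* is a maximal string $\lambda_{j+1},\dots,\lambda_{j+2K}$ of even parts for which $j$ is even. It splits into *groups* of equal parts. For $j\le i\le j+2K$ write
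$$c_{p_i}=(-t)^i(u_i+q_it+\cdots).$$
Consider a group in positions $j'+1,\dots,j'+2b$. Let $J'$ be the skew matrix obtained from $J_{\le j'+2b}$ by replacing $J_{\le j'}$ with zero. Formula (10) gives
$$\sum_{i=0}^{2b}u_{j'+i}Y^{2b-i}=\det(\omega_{\le j'+2b}+YJ')=\Bigl(\sum_{i=0}^{b}a_{j'+2i}Y^{b-i}\Bigr)^2, \tag{11}$$
where the polynomial being squared is the Pfaffian. (For related square conditions see [Spa, CM2].) At the ends of the group, $a_{j'}=\pi_{j'}$ and $a_{j'+2b}=\pi_{j'+2b}$. So the notation is consistent between adjacent groups. The $a_i$ are polynomials in $\xi$ that are algebraic over $S$. They lie in $S$ because $G_e^\circ$ is connected.

List all coefficients of the basic invariants, starting from the leading ones. For each run, replace its leading coefficients by its $a_i$, omitting the constants $u_0=a_0=1$. This shortens the list by $K$. At every other positive even vertex $j$, replace the leading coefficient by $\pi_j$. Let $\tilde R$ be the algebra generated by the resulting list. It contains $R$ and all the $\pi_j$.

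**Lemma 6.2.** The listed elements are algebraically independent, and $S\subset\tilde R$.

*Proof.* Let $\epsilon_a\in\{0,1\}$ be the parity of $p_a$, and let $n_o$ be the number of odd parts. The interval $(p_{a-1},p_a]$ contains $\frac12(\lambda_a+\epsilon_{a-1}-\epsilon_a)$ even integers. So the sum of the bounds (9) over the basic invariants is
$$\Sigma=\tfrac12\sum_aa\lambda_a+\tfrac12\sum_{a=1}^r\epsilon_{a-1}-\tfrac r2 .$$
The sum $\sum\epsilon_{a-1}$ counts $\frac12(n_o-\epsilon_r)$ odd parts, together with the $r-n_o-2\sum K$ even parts outside the runs. We have $\dim\mathfrak g^e=\sum a\lambda_a-\frac12(N+n_o)$ and $\ell=\frac12(N-\epsilon_r)$. Therefore
$$\Sigma+\sum_{\rm runs}K=\tfrac12\sum_aa\lambda_a-\tfrac14(n_o+\epsilon_r)=\tfrac12(\dim\mathfrak g^e+\ell).$$
For large $n$, the part of the list coming from degrees below $n$ has $n\ell-\Sigma-\sum K$ elements. They generate an algebra containing the coefficients of $\chi(\gamma)\bmod t^n$. By Lemma 5.1(2) they are algebraically independent. So $\tilde R$ is normal, and Lemma 6.1 gives $S\subset\tilde R$. ∎

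### 6.3 The algebra $S$

For a run, let $\Theta:a\mapsto(u_j,\dots,u_{j+2K})$ be the finite map defined by (11), and let $q=(q_j,\dots,q_{j+2K})$. We make two conventions.

- If $j=0$, omit $a_0$, $u_0$ and $q_0$.
- If the run ends at $r$, replace $u_r$ by $a_r$, and replace $q_r$ by the coefficient of $t^{r/2+1}$ in $\operatorname{Pf}\gamma$.

Let $C_{\rm run}\subset k[a,q]$ be the ring of polynomials invariant under all translations
$$(a,q)\longmapsto(a,\ q+d\Theta_a(\eta)). \tag{12}$$
Let $z_1,\dots,z_s$ be the generators of $\tilde R$ that come from leading coefficients outside the runs.

**Proposition 6.3.** $S=k[z_1,\dots,z_s]\otimes\bigotimes_{\rm runs}C_{\rm run}$.

*Proof.* For each run, the linear forms in $q$ over $k(a)$ that vanish on the image of $d\Theta_a$ form a space of dimension $K$. Let $\mathbb E$ be the field generated by all these forms, the $a_i$ and the $z_i$. It has transcendence degree $\ell$ and is algebraically closed in $\operatorname{Frac}\tilde R$. The right side of the proposition is $\tilde R\cap\mathbb E$.

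Give each component of $\Theta$ its degree in $\gamma_1$. Let $Q$ be a homogeneous polynomial of degree $D$ vanishing on the image of $\Theta$. Substitute into $Q$ the invariants $(-1)^ic_{p_i}$, with the Pfaffian in the last place if the run ends at $r$. We obtain $f\in k[\mathfrak g]^G$ with
$$f(\gamma)=t^DQ(\Theta(a)+tq+\cdots)=t^{D+1}\,dQ_{\Theta(a)}(q)+\cdots .$$
By (7), $dQ_{\Theta(a)}(q)\in S$. By generic smoothness, these elements span the linear forms above over $k(a)$. Hence $\mathbb E\subset k(X)^{G_e^\circ}$.

By Theorem A this extension is algebraic. With Lemma 6.2 we get $S\subset\tilde R\cap\mathbb E$. Conversely, an element of $\tilde R\cap\mathbb E$ is a polynomial in the coefficients of $\gamma$ and a $G_e^\circ$-invariant rational function of $\xi$. So it lies in $S$. ∎

### 6.4 Proof of Theorem D

For a run, let $2K'$ be the number of its parts that are smaller than $\lambda_1$. The condition in Theorem D says exactly that $K'\ge2$ for some run.

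**Removing the ends.** Suppose that the run begins with $2b$ parts equal to $\lambda_1$. Then $a_0=1$, and $\eta_2,\eta_4,\dots,\eta_{2b}$ translate $q_1,\dots,q_b$ by a triangular matrix with diagonal entries $2$. The other $\eta_i$ do not move $q_1,\dots,q_{2b}$. We may therefore set $q_1=\dots=q_b=0$ and discard these $b$ parameters without changing the invariant ring. Likewise, if the run ends at $r$ and $\eta_r$ remains, we set $q_r=0$ and discard $\eta_r$.

If $K'=0$, no parameters remain and $C_{\rm run}$ is polynomial. Otherwise let the remaining parts occupy positions $i_0+1,\dots,i_1$, where $i_1-i_0=2K'$. Up to adjoining free variables, $C_{\rm run}$ is the invariant ring of an action
$$q'\longmapsto q'+L(a)\eta'$$
obtained by differentiating (11). Here $q'$ contains all $q_i$ with $i_0<i<i_1$, and $\eta'$ contains all $\eta_i$ with $i$ even in that range. At each of the two ends, $q_i$ and $\eta_i$ are both present or both absent. The entries of $L$ are linear forms in the independent variables $a_{i_0},a_{i_0+2},\dots,a_{i_1}$.

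This invariant ring is bigraded by the degrees in $a$ and $q'$. Its part of degree one in $q'$ is the $k[a]$-module $M=\ker L^{\mathsf T}$, which has rank $K'$.

**The case $K'=1$.** The module $M$ is generated by one linear form $\phi$ with coprime coefficients. Every invariant lies in $k(a)[\phi]$, and hence in $k[a][\phi]$ by Gauss's lemma. So $S$ is polynomial if all runs have $K'\le1$.

**The case $K'\ge2$.** Let $\Omega=\operatorname{coker}L^{\mathsf T}$. This is the $k[a]$-module generated by symbols $da_i$, subject to the relations $du_i=0$ given by (11), and to $da_i=0$ at an absent end.

Choose an even $i$ with $i_0<i<i_1$. The class of $da_i$ in $\Omega$ is nonzero, because $L(0)=0$. Consider a point where one of $a_{i-2},a_i,a_{i+2}$ is nonzero. At that point, some Pfaffian polynomial $\Pi(Y)$ in (11) having $a_i$ as a coefficient is nonzero. The map $\dot\Pi\mapsto2\Pi\dot\Pi$ is then injective, so $da_i$ vanishes in $\Omega$ near that point.

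The nonzero element $da_i$ is thus supported in codimension at least $3$. So $\Omega$ has an associated prime of height at least $3$. By the Auslander–Buchsbaum formula, its projective dimension is at least $3$. Since $M$ is a second syzygy of $\Omega$, it is not free.

Suppose that $S$ were polynomial. By the reductions above it is multigraded, with degree zero part $k$, so it would have algebraically independent multihomogeneous generators. Take its part of degree one in the $q'$ of this run and of degree zero in the $q'$ of the other runs. This part would be free over the part of degree zero in all the $q'$. But it is obtained from $M$ by adjoining free variables to $k[a]$, so $M$ would be free. This contradiction proves Theorem D. ∎
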